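\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\cT}{\mathcal{T}}
\def\bone{{\mathbf 1}}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{claim}[definition]{Claim}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{remark}{Remark}

\title{\textbf{An Alon-Boppana Theorem for the Non-Backtracking Spectrum of Irregular Graphs}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We establish a sharp Alon-Boppana theorem for the non-backtracking matrix of an irregular graph. If $G$ has $n$ nodes, average degree $d>2$ and maximum degree $n^{o(1)}$, and if $\lambda_1\geq|\lambda_2|\geq\cdots$ are its non-backtracking eigenvalues, then
\[ |\lambda_2| \geq \sqrt{d-1}-o_n(1). \]
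This is the value attained by Ramanujan graphs. Nothing is assumed about the girth, and no lower order term in $d$ is lost.

The bound comes from a general principle, which also holds with weights: unless many eigenvalues have modulus larger than $\theta>1$, one can bring $\lambda_1$ down to about $\theta^2$ by deleting a small fraction of the edges. Thus the square root in the graph Riemann hypothesis $|\lambda_2|\leq\sqrt{\lambda_1}$ cannot be improved. We deduce a non-backtracking version of Greenberg's theorem on covers. We also prove the conjecture of Bordenave, Lelarge and Massouli\'e that $|\lambda_2|\rightarrow\sqrt d$ in the Erd\H{o}s-R\'enyi graph $G(n,d/n)$, for every $d>1$.

Finally, we prove a converse for bounded-degree graphs with few short cycles. This determines the radius of the bulk of the non-backtracking spectrum for all such graphs.
\end{abstract}

\newpage

\section{Introduction}

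The Alon-Boppana theorem \cite{Nilli91} says that the second adjacency eigenvalue of a $d$-regular graph on $n$ vertices is at least $2\sqrt{d-1}-o_n(1)$. It is the reason that Ramanujan graphs \cite{LPS88}, whose non-trivial eigenvalues are at most $2\sqrt{d-1}$ in absolute value, are optimal expanders, and that random regular graphs are nearly optimal \cite{Friedman08}.

Any definition of Ramanujan graphs for the irregular or weighted case calls for a lower bound of the same kind. The matrices associated with an irregular graph no longer determine each other's spectra, so each choice of matrix poses its own problem. We review three such choices.

\subsubsection*{Adjacency Matrices}
Greenberg \cite{G95} proved that the second eigenvalue of a large finite cover of a fixed graph is at least the spectral radius of the universal cover, up to $o_n(1)$. Hoory \cite{Hoory05} and Jiang \cite{Jiang19} obtained the bound $2\sqrt{d-1}-o(1)$ for graphs whose average degree remains at least $d$ after the removal of any ball of large radius.

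\subsubsection*{Laplacians}
For the normalized Laplacian, Young \cite{Young11} showed that one cannot simply substitute the average degree in the regular bound. For the non-normalized Laplacian, Srivastava and Trevisan \cite{ST18} showed that, in a large weighted graph of average degree $d$ and girth more than $2d^{1/8}+1$, the ratio of the extreme non-trivial eigenvalues is at least $1+4/\sqrt d-O(d^{-5/8})$. This agrees with the Ramanujan value to first order in $1/\sqrt d$.

\subsubsection*{Non-Backtracking Matrices}
Each of the $m$ edges $\{u,v\}$ of a graph gives two {\em arcs} $uv$ and $vu$. The non-backtracking matrix $B$ is indexed by the arcs. Its $(uv,vv')$ entry is $1$ when $v'\neq u$, and all its other entries are $0$. We denote its eigenvalues, counted with algebraic multiplicity, by
\[ \lambda_1\geq|\lambda_2|\geq\cdots\geq|\lambda_{2m}| . \]
The reciprocals of the nonzero ones are the poles of the Ihara zeta function. A connected non-bipartite $d$-regular graph has $\lambda_1=d-1$, and it is Ramanujan exactly when $|\lambda_2|\leq\sqrt{d-1}$. Accordingly, Stark and Terras (see \cite{Terras11}) say that an irregular graph satisfies the {\em Riemann hypothesis} if no eigenvalue has modulus strictly between $\sqrt{\lambda_1}$ and $\lambda_1$.

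There is good evidence that this is the right threshold. Angel, Friedman and Hoory \cite{AFH15} showed that $\sqrt{\lambda_1}$ is the non-backtracking spectral radius of the universal cover. Bordenave \cite{Bordenave20} proved that the new eigenvalues of a random cover of a fixed graph have modulus at most $\sqrt{\lambda_1}+o(1)$. Bordenave, Lelarge and Massouli\'e \cite{BLM18}, in their work on spectral community detection \cite{KMM13}, proved that for every $d>1$ the random graph $G(n,d/n)$ satisfies, with high probability,
\begin{equation}\label{eq.blm}
\lambda_1=d+o(1),\qquad |\lambda_2|\leq\sqrt d+o(1).
\end{equation}

The Alon-Boppana side of this theory has been missing. The authors of \cite{BLM18} conjectured that the second bound in \eqref{eq.blm} is tight, and they proved a weaker statement about singular values of powers of $B$. The same value was predicted by Saade, Krzakala and Zdeborov\'a \cite{SKZ14} with the non-rigorous cavity method. The only general lower bounds that we know of involve the minimum degree \cite{KS00}, or the geometric mean of the numbers $\deg(v)-1$, which can be read off from $\det B$.

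The obstacle is that $B$ is not normal. Its eigenvalues are not controlled by Rayleigh quotients, and a perturbation of small rank can move all the eigenvalues of a non-normal matrix. The analogous statement for directed graphs is in fact false: all the non-trivial eigenvalues of a de Bruijn graph are zero.

\subsection{Our Results}

All graphs are finite and simple. In a {\em weighted} graph the edges have weights $w_e\in(0,1]$, and the $(uv,vv')$ entry of $B=B(w)$ is $w_{vv'}$. The {\em growth rate} $\rho(G)$ is the spectral radius of the matrix $B(w^2)$ formed with the squared weights. If $G$ is unweighted, then $\rho(G)=\lambda_1$.

\subsubsection{Alon-Boppana Bounds on $|\lambda_2|$}

Our first bound is in terms of the average degree.

\begin{theorem}\label{th.avg}
For every $d>2$ and $\epsilon>0$ there is a constant $C$ such that every unweighted graph with $n$ vertices, average degree at least $d$ and maximum degree $\Delta$ has at least $n/\Delta^C$ non-backtracking eigenvalues of modulus larger than $\sqrt{d-1}-\epsilon$. In particular, if $d$ is fixed and $\Delta=n^{o(1)}$, then
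\[ |\lambda_2|\geq\sqrt{d-1}-o_n(1). \]
\end{theorem}

For integer $d$, random $d$-regular graphs attain this bound \cite{Friedman08,Bordenave20}, so nothing can be gained by making the degrees unequal. The next two theorems match the upper bounds of \cite{Bordenave20} and \cite{BLM18}. The first is the analog of Greenberg's theorem, and the second settles the conjecture of Bordenave, Lelarge and Massouli\'e.

\begin{theorem}\label{th.cover}
Let $G_0$ be a connected weighted graph with $\rho(G_0)>1$, and let $\epsilon>0$. There is a $c>0$ such that every $n$-vertex cover of $G_0$ has at least $cn$ non-backtracking eigenvalues of modulus larger than $\sqrt{\rho(G_0)}-\epsilon$.
\end{theorem}

\begin{theorem}\label{th.er}
Let $d>1$ and $\epsilon>0$. There is a $c>0$ such that, with high probability, $G(n,d/n)$ has at least $cn$ non-backtracking eigenvalues of modulus larger than $\sqrt d-\epsilon$. Consequently $|\lambda_2|\rightarrow\sqrt d$ in probability.
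\end{theorem}

All three follow from our main result.

\begin{theorem}\label{th.main}
For every $\theta>1$ and $\epsilon>0$ there is a constant $C$ such that every weighted graph $G$ with $m$ edges has at least one of the following properties:
\begin{enumerate}
\item[(A)] at least $m/(2+\lambda_1)^C$ eigenvalues of $B$ have modulus larger than $\theta$;
\item[(B)] there is a set $X$ of edges, of total weight at most $\epsilon m$, such that $\rho(G-X)\leq(1+\epsilon)\theta^2$.
\end{enumerate}
\end{theorem}

Some deletion must be allowed in (B), because a disjoint clique of constant size can determine $\rho(G)$ while contributing only a constant number of eigenvalues. We make no attempt to optimize $C$, and we do not know whether the bound on $|\lambda_2|$ in Theorem \ref{th.avg} holds without the assumption $\Delta=n^{o(1)}$.

The proof estimates $\log|\det(I-tB)|$ in two ways, at a real number $t$ slightly below $1/\theta$. Suppose for now that the girth is large. If (A) fails, then the logarithm is well approximated by a truncation of the series $-\sum_j t^j\,\tr B^j/j$, whose first terms vanish. So the logarithm is close to zero on the scale of $m$.

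On the other hand, the Ihara-Bass formula expresses $\det(I-tB)$ through a {\em symmetric} matrix. Local information cannot bound its determinant from below, but it does bound it from above. We write this upper bound in terms of the effective conductances of an electrical network on the universal cover. We then show that each edge that has substantial conductance on both of its sides makes a strictly negative contribution. Hence there are few such edges, and we deduce (B).

Short cycles affect both estimates, and the discrepancy has the wrong sign. It is small, however, unless much current escapes from the short cycles. In that case the currents from different cycles must meet, and this creates more closed non-backtracking walks than the spectrum allows.

Several ingredients come from earlier work. The link between conductance and growth of trees is due to Lyons \cite{Lyons90}. The view of the spectral edge as a phase transition in a recursion on a tree appears in \cite{SKZ14}. The factorization in Claim \ref{claim.series} is a form of an identity of Anantharaman \cite{Anantharaman17}. For regular graphs, Ab\'ert, Glasner and Vir\'ag \cite{AGV16} showed that many short cycles force large eigenvalues. The stability of test functions under edge deletions, as in Claim \ref{claim.robust}, was used for block models by Mohanty, Raghavendra and Wu \cite{MRW24}.

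\subsubsection{The Radius of the Bulk}

Theorem \ref{th.main} is tight for every bounded-degree family with few short cycles, whether or not it is random.

\begin{theorem}\label{th.bulk}
Consider a sequence of unweighted graphs of bounded degree, with $m\rightarrow\infty$ edges and with $o(m)$ cycles of each fixed length. For every $\theta\geq1$ the following are equivalent:
\begin{enumerate}
\item[(i)] all but $o(m)$ eigenvalues of $B$ have modulus at most $\theta+o(1)$;
\item[(ii)] one can delete $o(m)$ edges so that the remaining graph has $\lambda_1\leq\theta^2+o(1)$.
\end{enumerate}
\end{theorem}

\section{Preliminaries}

Let $G=(V,E)$ have $n$ vertices and $m\geq1$ edges. A walk $p=(u_0,\ldots,u_k)$, of length $|p|=k\geq0$, is non-backtracking if $u_{i+1}\neq u_{i-1}$ for $0<i<k$. A {\em circuit} is a non-backtracking walk of positive length with $u_k=u_0$ and $u_{k-1}\neq u_1$. A circuit has a starting point and a direction, and it may repeat vertices and edges.

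If $y$ is a function on the arcs, then $y(p)$ denotes the product of its values along $p$, and $B(y)$ is the matrix with entries $B(y)_{uv,vv'}=y_{vv'}$ for $v'\neq u$. A function on the edges is viewed as a function on the arcs. Expanding the trace gives
\begin{equation}\label{eq.trace}
\tr B(y)^j=\sum_{\omega\ \mathrm{circuit},\ |\omega|=j}y(\omega).
\end{equation}
Let $H(y)$ be the $V\times V$ matrix whose nonzero entries are
\[ H(y)_{uu}=1+\sum_{v\sim u}\frac{y_{uv}y_{vu}}{1-y_{uv}y_{vu}},\qquad
H(y)_{uv}=-\frac{y_{uv}}{1-y_{uv}y_{vu}}\quad(v\sim u). \]
The weighted Ihara-Bass formula of Watanabe and Fukumizu \cite{WF09} is the identity of rational functions
\begin{equation}\label{eq.ihara}
\det(I-B(y))=\det H(y)\cdot\prod_{\{u,v\}\in E}(1-y_{uv}y_{vu}).
\end{equation}
For $y:E\rightarrow(0,1)$ the matrix $H(y)$ is symmetric, with quadratic form
\begin{equation}\label{eq.form}
f^TH(y)f=\sum_uf_u^2+\sum_{e=\{u,v\}}\frac{y_e^2(f_u^2+f_v^2)-2y_ef_uf_v}{1-y_e^2}.
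\end{equation}

\begin{claim}\label{claim.index}
Let $y:E\rightarrow(0,1)$. The number of negative eigenvalues of $H(y)$ is at most the number of real eigenvalues of $B(y)$ that are larger than $1$. If $B(y)$ has spectral radius less than $1$, then $H(y)\succ0$.
\end{claim}

\begin{proof}
Follow $H(\tau y)$ as $\tau$ goes from $0$ to $1$, starting from $H(0)=I$. If the kernel has dimension $k$ at $\tau_0$, then the number of negative eigenvalues changes by at most $k$ there. Also, the determinant vanishes to order at least $k$ at $\tau_0$, so by \eqref{eq.ihara} the number $1/\tau_0$ is an eigenvalue of $B(y)$ of multiplicity at least $k$. Both statements follow.
\end{proof}

\begin{claim}\label{claim.robust}
Let $y:E\rightarrow(0,1)$ and $X\subseteq E$. Suppose that the matrix $B(y)$ of $G-X$ has spectral radius less than $1$. Then, in $G$, every $f:V\rightarrow[-1,1]$ satisfies $f^TH(y)f\geq-2\sum_{e\in X}y_e$.
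\end{claim}

\begin{proof}
The form \eqref{eq.form} of $G-X$ is nonnegative by Claim \ref{claim.index}. The term of each edge $e\in X$ is at least $(2y_e^2-2y_e)|f_uf_v|/(1-y_e^2)\geq-2y_e$.
\end{proof}

For the rest of this section fix $x:E\rightarrow(0,1)$. Write $H(x)=D-W$, where $D$ is diagonal and
\[ D_u=1+\sum_{v\sim u}\frac{x_{uv}^2}{1-x_{uv}^2},\qquad W_{uv}=\frac{x_{uv}}{1-x_{uv}^2}, \]
and let $N=D^{-1}W$. Note that for every arc $uv$
\begin{equation}\label{eq.fixed}
D_u-\sum_{v'\neq v}W_{uv'}x_{uv'}=\frac1{1-x_{uv}^2}.
\end{equation}
Define power series $F_{uv}(z)$, one for each arc, by the recursion
\begin{equation}\label{eq.F}
F_{uv}=zN_{uv}+z\sum_{v'\neq v}N_{uv'}F_{v'u}F_{uv}.
\end{equation}
(They count first-passage walks in the universal cover.) Iterating \eqref{eq.F} from $F=0$ gives polynomials with nonnegative coefficients, which increase coefficientwise to $F$. At $z=1$ the right-hand side is a monotone map, and by \eqref{eq.fixed} it has $x$ as a fixed point. Hence $F_{uv}(1)\leq x_{uv}$. Set
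\[ R_u=1-z\sum_vN_{uv}F_{vu},\qquad\pi_{\{u,v\}}=F_{uv}F_{vu},\qquad
\cT=-\sum_u\log R_u+\sum_e\log(1-\pi_e). \]
We have $R_u(1)\geq1/D_u$ and $\pi_e(1)<1$, so all these series converge absolutely for $|z|\leq1$, and
\begin{equation}\label{eq.T1}
\cT(1)\leq\sum_u\log D_u.
\end{equation}

\begin{claim}\label{claim.series}
The series $\cT$ has nonnegative coefficients, and as formal power series
\[ \sum_{k\geq1}\frac{z^k}k\tr N^k=\cT(z)+\sum_{j\geq1}\frac1j\tr B(F(z))^j. \]
\end{claim}

\begin{proof}
For $e=\{u,v\}$, equation \eqref{eq.F} can be written as $F_{uv}R_u=zN_{uv}(1-\pi_e)$. It follows that $I-zN=\mathrm{diag}(R)\,H(F)$. Taking $-\log\det$ and using \eqref{eq.ihara} gives the identity.

The same equation gives
\[ \pi_eR_uR_v=z^2N_{uv}N_{vu}(1-\pi_e)^2,\qquad\frac1{R_u}-1=\sum_{e\ni u}\frac{\pi_e}{1-\pi_e}. \]
Take the logarithmic derivative of the first relation, multiply by $\pi_e/(1-\pi_e)$, and sum over $e$. By the second relation, the result is
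\[ \sum_e\frac{\pi_e'(1+\pi_e)}{(1-\pi_e)^2}+\sum_u\frac{R_u'}{R_u}\left(\frac1{R_u}-1\right)=\frac1z\sum_u\left(\frac1{R_u}-1\right). \]
Differentiating the second relation gives $\sum_uR_u'/R_u^2=-2\sum_e\pi_e'/(1-\pi_e)^2$, so the left-hand side equals $\cT'$. The right-hand side has nonnegative coefficients, and $\cT(0)=0$.
\end{proof}

Now fix also $\eta\in(0,1)$, and evaluate all series at $z=1/(1+\eta)$. Define the {\em conductances}
\[ c_{uv}=W_{uv}(x_{uv}-F_{uv})\geq0,\qquad a_u=\eta D_u+\sum_{v\sim u}c_{vu},\qquad a_{uv}=a_u-c_{vu}, \]
and write $\gamma(a)=a/(1+a)$. One may think of an electrical network on the universal cover in which every vertex has a small leak to the ground. Then $a_u$ is the conductance from $u$ to the ground, $c_{vu}$ is the part that passes through $v$, and $a_{uv}$ is the part that avoids $v$. We will use only the following relations.

\begin{claim}\label{claim.cond}
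For every arc $uv$, with $s=x_{uv}^2$, we have
\[ F_{uv}=\frac{x_{uv}}{1+(1-s)a_{uv}},\qquad c_{uv}=\frac{s\,a_{uv}}{1+(1-s)a_{uv}},\qquad1+a_u=(1+\eta)D_uR_u. \]
In particular,
\[ 0<c_{uv}\leq s\,a_{uv},\qquad c_{uv}<\frac s{1-s},\qquad\gamma(c_{uv})=s\,\gamma(a_{uv}),\qquad\eta\leq a_{uv}\leq a_u\leq(1+\eta)D_u. \]
\end{claim}

\begin{proof}
By \eqref{eq.F} and \eqref{eq.fixed},
\[ \frac{W_{uv}}{F_{uv}}=(1+\eta)D_u-\sum_{v'\neq v}W_{uv'}F_{v'u}=\frac1{1-s}+a_{uv}. \]
This is the first identity, and the second follows by substitution. The third is the same computation with the sum taken over all neighbors of $u$. The remaining statements are immediate from these identities and the definitions.
\end{proof}

We call an edge $\{u,v\}$ {\em $\zeta$-two-sided} if $a_{uv}\geq\zeta$ and $a_{vu}\geq\zeta$.

\section{Proof of Theorem \protect\ref{th.main}}

We may assume that $\epsilon<1$ and that $G$ has no isolated vertices, so that $n\leq2m$. Let $r$ be the number of eigenvalues of $B$ of modulus larger than $\theta$, and let $\Lambda=2+\lambda_1$. Fix $\delta\in(0,1/4)$ such that $(1+\delta)/(1-2\delta)^2\leq1+\epsilon$. We will work with $x=tw$, where
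\begin{equation}\label{eq.t}
\frac{1-2\delta}\theta\leq t\leq\frac{1-\delta}\theta.
\end{equation}
In this section the constants in $O(\cdot)$ and $\Omega(\cdot)$ depend only on $\theta$ and $\delta$. For example, $1/(1-x_e^2)=O(1)$ and $\sum_uD_u=O(m)$.

Most of the work is in showing that there are few two-sided edges when (A) fails.

\begin{lemma}\label{lem.main}
For every $\zeta\in(0,1)$ there are $\eta$ and $C$, depending only on $\theta,\epsilon,\delta,\zeta$, with the following property. If $r<m/\Lambda^C$, then for some $t$ satisfying \eqref{eq.t} the $\zeta$-two-sided edges have total weight at most $\epsilon m/2$.
\end{lemma}

\begin{proof}
We will choose $\eta$, an integer $L$, an odd integer $K$, and finally $C$, in this order. Let $\ell=\lceil1/\eta\rceil$. We write $o_C(m)$ for a quantity whose ratio to $m$ tends to zero as $C\rightarrow\infty$, uniformly in $G$, when the other parameters are fixed. Since $\Lambda\geq2$, we have $r\Lambda^j=o_C(m)$ for each fixed $j$.

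We first bound $|\det(I-tB)|$ from below. By Chebyshev's theorem, a monic polynomial of degree $r$ has modulus at least $(b/4)^r$ somewhere on every real interval of length $b$. So we can fix $t$ satisfying \eqref{eq.t} such that
\[ \prod_{i\leq r}|1-t\lambda_i|\geq\theta^r\prod_{i\leq r}|t-1/\lambda_i|\geq(\delta/4)^r. \]
Let $\nu_j=\tr B(x)^j=\sum_i(t\lambda_i)^j$. We have $|t\lambda_i|\leq1-\delta$ for $i>r$, and $|t\lambda_i|\leq\Lambda$ for all $i$. Hence, once $C$ is large enough,
\begin{equation}\label{eq.nu}
0\leq\nu_j\leq3m(1-\delta)^j\qquad\text{for all }j\leq4\ell+2L.
\end{equation}
Expand $\log(1-t\lambda_i)$ to order $L$ for $i>r$. The indices $i\leq r$ contribute $o_C(m)$ to each $\nu_j$ with $j\leq L$, so
\begin{equation}\label{eq.lower}
\log|\det(I-B(x))|\geq-\sum_{j\leq L}\frac{\nu_j}j-O\left((1-\delta)^Lm\right)-o_C(m).
\end{equation}

Next we bound the same determinant from above. The matrix $N$ is similar to $D^{-1/2}WD^{-1/2}$, so its eigenvalues are real. None of them equals $1$, since the determinant is nonzero, and by Claim \ref{claim.index} at most $r$ of them exceed $1$. The same claim gives $H(x/\Lambda)\succ0$. The diagonal entries of $H(x/\Lambda)$ are at most the $D_u$, and its off-diagonal entries are at most $-(1-t^2)W_{uv}/\Lambda$. Thus $f^TWf\leq O(\Lambda)f^TDf$ for all $f\geq0$, and by the Perron-Frobenius theorem $N$ has spectral radius $O(\Lambda)$.

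Since $K$ is odd, every real $\mu<1$ satisfies
\[ \log|1-\mu|+\sum_{k\leq K}\frac{\mu^k}k=-\int_0^\mu\frac{\tau^K}{1-\tau}\,d\tau\leq0. \]
The sum of the left-hand side over the eigenvalues $\mu>1$ of $N$ is at most $r(K+1)\,O(\Lambda)^K=o_C(m)$. Therefore
\[ \log|\det H(x)|\leq\sum_u\log D_u-\sum_{k\leq K}\frac1k\tr N^k+o_C(m). \]
Let $P(z)=\cT(z)+\sum_{j\leq L}\frac1j\tr B(F(z))^j$. By Claim \ref{claim.series}, its $k$-th coefficient lies between $0$ and $\frac1k\tr N^k$. By \eqref{eq.T1}, \eqref{eq.nu} and $F(1)\leq x$, we have $P(1)=O(m)$. So at $z=1/(1+\eta)$
\[ P(z)\leq\sum_{k\leq K}\frac1k\tr N^k+O(z^Km). \]
From now on all series are evaluated at this $z$. Together with \eqref{eq.ihara}, the last two displays give
\begin{equation}\label{eq.upper}
\log|\det(I-B(x))|\leq\Phi-\sum_{j\leq L}\frac1j\tr B(F)^j+O(z^Km)+o_C(m),
\end{equation}
where
\[ \Phi=\sum_e\log(1-x_e^2)+\sum_u\log D_u-\cT. \]
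The next two propositions bound the two main terms of \eqref{eq.upper}.

\begin{prop}\label{prop.tree}
If $Y$ is the set of $\zeta$-two-sided edges, then
\[ \Phi\leq O(\eta m)-\Omega(\zeta^3)\sum_{e\in Y}w_e^4. \]
\end{prop}

\begin{proof}
Let $\psi(a)=\log(1+a)/a\leq1$. By Claim \ref{claim.cond},
\[ \log(D_uR_u)\leq a_u\psi(a_u)\leq\eta D_u+\sum_{v\sim u}c_{vu}\psi(a_u). \]
Hence $\Phi\leq\eta\sum_uD_u-\sum_eg_e$, where for $e=\{u,v\}$
\[ g_e=\log\frac{1-F_{uv}F_{vu}}{1-x_e^2}-c_{vu}\psi(a_u)-c_{uv}\psi(a_v). \]
Fix $e$, and write $s=x_e^2$, $\tau_e=(1-s)/s$, $\alpha=c_{uv}$, $\beta=c_{vu}$ and $\sigma=\alpha+\beta$. Recall that $\alpha,\beta<1/\tau_e$. For $0\leq\tau\leq\tau_e$ define
\[ Z=1+\sigma-\tau\alpha\beta,\qquad A_1=\beta+\frac{(1+\tau)\alpha}{1-\tau\alpha},\qquad A_2=\alpha+\frac{(1+\tau)\beta}{1-\tau\beta}, \]
\[ g(\tau)=\log Z-\beta\psi(A_1)-\alpha\psi(A_2). \]
We have $F_{uv}=x_e(1-\tau_e\alpha)$ and $a_{uv}=(1+\tau_e)\alpha/(1-\tau_e\alpha)$, and similarly for $vu$. So at $\tau=\tau_e$ we get $Z=(1-F_{uv}F_{vu})/(1-s)$, $A_1=a_u$ and $A_2=a_v$. This shows that $g(\tau_e)=g_e$. Also $g(0)=0$.

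Since $1+A_1=Z/(1-\tau\alpha)$, we have $dA_1/d\tau=\alpha(1+\alpha)(1+A_1)^2/Z^2$, and similarly for $A_2$. Thus
\[ g'(\tau)=\frac{\alpha\beta}{Z^2}\Big((1+\alpha)J(A_1)+(1+\beta)J(A_2)-Z\Big),\qquad
J(a):=-(1+a)^2\psi'(a)=\sum_{i\geq0}\frac{\gamma(a)^i}{i+2}. \]
The function $J$ is increasing. Comparing its series term by term with
\[ \frac{1+\sigma}{2+\sigma}=\frac1{2-\gamma(\sigma)}=\sum_{i\geq0}\frac{\gamma(\sigma)^i}{2^{i+1}} \]
gives $J(\sigma)\geq\frac{1+\sigma}{2+\sigma}+\frac{\gamma(\sigma)}{12}$. As $A_1,A_2\geq\sigma$ and $Z\leq1+\sigma$, the bracket in $g'(\tau)$ is at least $(2+\sigma)J(\sigma)-(1+\sigma)\geq\sigma/12$. Integrating,
\[ g_e\geq\frac{\tau_e}{12}\cdot\frac{\alpha\beta\sigma}{(1+\sigma)^2}\geq0. \]
The last fraction is increasing in $\alpha$ and in $\beta$. If $e\in Y$, then $\alpha,\beta\geq s\zeta/2$ by Claim \ref{claim.cond}, so $g_e\geq(1-s)s^2\zeta^3/192=\Omega(\zeta^3w_e^4)$.
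\end{proof}

\begin{prop}\label{prop.circuits}
For every $j\leq L$,
\[ \frac1j\tr B(F)^j\geq\frac{\nu_j}j-O\left(\sqrt\eta\,(1-\delta)^jm\right). \]
\end{prop}

\begin{proof}
Let $b(u)$ be the sum of $x(\omega)$ over the circuits $\omega$ of length $j$ that start at $u$. By Claim \ref{claim.cond} we have $F_{uv}\geq x_{uv}(1-\gamma(a_u))$. So a circuit $\omega=(u_0,\ldots,u_j)$ satisfies $F(\omega)\geq x(\omega)\left(1-\sum_{i<j}\gamma(a_{u_i})\right)$. By \eqref{eq.trace} and rotation of circuits,
\[ \frac1j\tr B(F)^j\geq\frac{\nu_j}j-S,\qquad S:=\sum_ub(u)\gamma(a_u). \]

To bound $S$ we follow the current. Consider the non-backtracking random walk which, at a vertex $v$, stops with probability proportional to $\eta D_v$ and moves to each allowed neighbor $v'$ with probability proportional to $c_{v'v}$. The normalizing constant is $a_v$ at the start, and it is $a_{vu}$ if the walk came from $u$. For a non-backtracking walk $p=(u_0,\ldots,u_k)$, start the random walk at $u_0$. Let $\chi(p)$ be $\gamma(a_{u_0})$ times the probability that its whole trajectory is $p$, and let $\phi(p)$ be $\gamma(a_{u_0})$ times the probability that its trajectory begins with $p$. By Claim \ref{claim.cond},
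\begin{equation}\label{eq.flow}
\chi(p)=\frac{\eta D_{u_k}}{1+a_{u_0}}\prod_{i=1}^k\frac{c_{u_iu_{i-1}}}{a_{u_iu_{i-1}}}\leq\eta D_{u_k}x(p)^2,\qquad
\phi(p)=\frac{c_{u_ku_{k-1}}}{1+a_{u_0}}\prod_{i=1}^{k-1}\frac{c_{u_iu_{i-1}}}{a_{u_iu_{i-1}}}=O(x(p)^2).
\end{equation}
(For $k=0$ we have $\phi(p)=\gamma(a_{u_0})\leq1$, so the last bound still holds.)

At every step the walk stops with probability at least $\eta/(1+\eta)$. So it has length at most $\ell$ with probability at least $1/2$. Writing $b(p)=b(u_0)$, we get $S\leq2\sum_{|p|\leq\ell}b(p)\chi(p)$. Now group the walks by their last vertex $v$, and apply the Cauchy-Schwarz inequality with weights $D_v$. By the first bound in \eqref{eq.flow},
\[ S^2\leq4\Big(\sum_vD_v\Big)\sum_v\frac1{D_v}\Big(\sum_{|p|\leq\ell,\ p\text{ ends at }v}b(p)\chi(p)\Big)^2
\leq O(\eta m)\sum_{p,p'}b(p)b(p')\chi(p)x(p')^2, \]
where the last sum is over pairs of walks of length at most $\ell$ with the same last vertex.

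Remove from such a pair its longest common final segment, leaving walks $q,q'$. We have $x(p')\leq x(q')$. For fixed $q,q'$, the sum of $\chi(p)$ over all possible removed segments is at most $\phi(q)=O(x(q)^2)$. Moreover, $q$ followed by the reverse of $q'$ is a non-backtracking walk of some length $k\leq2\ell$, and each such walk arises from at most $k+1$ pairs $(q,q')$. Recalling the definition of $b$, we obtain
\begin{equation}\label{eq.triples}
S^2\leq O(\eta m)\sum_{(\omega,p,\omega')}(|p|+1)\,x(\omega)\,x(p)^2\,x(\omega').
\end{equation}
Here $p$ is a non-backtracking walk of length at most $2\ell$, and $\omega,\omega'$ are circuits of length $j$ that start at the first and at the last vertex of $p$, respectively.

Call a triple {\em reduced} if $|p|=0$, or if the first edge of $p$ is neither the first nor the last edge of $\omega$ and the last edge of $p$ is neither the first nor the last edge of $\omega'$. Let a bar denote reversal. For a reduced triple with $|p|=k\geq1$, the concatenation $\omega\,p\,\omega'\,\bar p$ is a circuit of length $2j+2k$, and it determines the triple. If $|p|=0$, then at least one of $\omega\omega'$ and $\omega\overline{\omega'}$ is a circuit, because the first and last edges of a circuit are distinct. Hence the sum of $x(\omega)x(p)^2x(\omega')$ over the reduced triples with $|p|=k$ is at most $2\nu_{2j+2k}$.

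Every triple can be reduced as follows. Remove the longest initial segment of $p$ that runs around $\omega$ (in either direction, and possibly many times), and move the starting point of $\omega$ along this segment. From what remains of $p$, remove the longest final segment that runs around $\omega'$, and move the starting point of $\omega'$ in the same way. The result is reduced, because the segments are maximal and $p$ does not backtrack. The original triple is determined by the reduced one together with the signed lengths $i,i'$ of the two removed segments. These segments contribute a factor of at most $t^{2|i|+2|i'|}$ to $x(p)^2$. Also $|p|+1\leq(|i|+1)(|i'|+1)(k+1)$, where $k$ is the remaining length. So the sum in \eqref{eq.triples} is at most
\[ \Big(\sum_{i\in\mathbb Z}(|i|+1)t^{2|i|}\Big)^2\sum_{k=0}^{2\ell}2(k+1)\nu_{2j+2k}=O\left((1-\delta)^{2j}m\right), \]
by \eqref{eq.nu}. This gives $S=O(\sqrt\eta\,(1-\delta)^jm)$.
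\end{proof}

Substitute the two propositions into \eqref{eq.upper}, and compare with \eqref{eq.lower}. The sums $\sum_{j\leq L}\nu_j/j$ cancel, leaving
\[ \zeta^3\sum_{e\in Y}w_e^4\leq O(m)\left(\sqrt\eta+(1-\delta)^L+(1+\eta)^{-K}\right)+o_C(m). \]
Choose $\eta$, $L$, $K$ and $C$ in turn so that the right-hand side is at most $\zeta^3(\epsilon/2)^4m$. H\"older's inequality then gives $\sum_{e\in Y}w_e\leq\epsilon m/2$.
\end{proof}

To finish the proof of the theorem, we delete the two-sided edges and a few more.

\begin{proof}[Proof of Theorem \ref{th.main}]
Consider the levels $h=2^{-i}\delta$ for $i=1,\ldots,M$. Say that an arc $uv$ {\em crosses} $h$ if $c_{uv}<h\leq a_{uv}$. In this case Claim \ref{claim.cond} gives $c_{uv}\geq x_{uv}^2h/2$, so $h$ lies in the interval $(c_{uv},2c_{uv}/x_{uv}^2]$. Thus an arc of an edge $e$ crosses at most $1+\log_2(2/x_e^2)=O(1/w_e)$ levels. By averaging, for every $\eta$ and every $t$ satisfying \eqref{eq.t}, there is a level $h$ such that the edges with an arc crossing $h$ have total weight $O(m/M)$. Fix $M$ so that this is at most $\epsilon m/2$.

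Apply Lemma \ref{lem.main} with $\zeta=(1-\theta^{-2})2^{-M}\delta$. Suppose that (A) fails, take $\eta$ and $t$ from the lemma, and choose $h$ as above. Let $X$ consist of the $\zeta$-two-sided edges and the edges with an arc crossing $h$. Its total weight is at most $\epsilon m$.

Call an arc $uv$ of $G-X$ {\em heavy} if $a_{uv}\geq h$, and {\em light} otherwise. Suppose that $uv$ is heavy and that $vv'$ is an arc with $v'\neq u$. Since $uv$ does not cross $h$, we have $c_{uv}\geq h$. Since its edge is not two-sided, we have $a_{vu}<\zeta$. Therefore
\[ h\leq c_{uv}\leq a_{vv'}\leq a_v=c_{uv}+a_{vu}<\theta^{-2}a_{uv}+\zeta\leq a_{uv}. \]
So a heavy arc can only be followed by a heavy arc with a smaller value of $a$. It follows that the matrix $B(x^2)$ of $G-X$ is block triangular, and that its block of heavy arcs is nilpotent.

A light arc satisfies $x_{uv}^2a_{uv}\leq(1+\delta)c_{uv}$. So for every light arc $vv'$
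\[ \sum_{u\neq v':\ uv\text{ light}}x_{uv}^2a_{uv}\leq(1+\delta)\,a_{vv'}. \]
This says that the positive row vector $\xi_{uv}=x_{uv}^2a_{uv}$ satisfies $\xi B(x^2)\leq(1+\delta)\xi$ on the block of light arcs. Hence $t^2\rho(G-X)\leq1+\delta$, and (B) follows from \eqref{eq.t} and the choice of $\delta$.
\end{proof}

\section{Proofs of Theorems \protect\ref{th.avg}, \protect\ref{th.cover} and \protect\ref{th.er}}

With Theorem \ref{th.main} in hand, a single bounded test function certifies many large eigenvalues.

\begin{lemma}\label{lem.test}
Let $\theta>1$, $0<y<1/\theta^2$ and $\kappa>0$. There is a constant $C$ such that, if some $f:V\rightarrow[-1,1]$ satisfies $f^TH(yw^2)f\leq-\kappa m$, then at least $m/(2+\lambda_1)^C$ eigenvalues of $B$ have modulus larger than $\theta$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{th.main} with an $\epsilon<\kappa/2$ such that $(1+\epsilon)\theta^2y<1$. If (B) held, then Claim \ref{claim.robust} would give $f^TH(yw^2)f\geq-2\epsilon m>-\kappa m$. So (A) holds.
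\end{proof}

In each proof below, $\theta$ is the threshold in the statement being proved. By decreasing $\epsilon$ we may assume that $\theta>1$.

\begin{proof}[Proof of Theorem \ref{th.avg}]
Take $1/(d-1)<y<1/\theta^2$. By \eqref{eq.form},
\[ \bone^TH(y)\bone=n-\frac{2my}{1+y}\leq2m\left(\frac1d-\frac y{1+y}\right), \]
and the last factor is a negative constant. Apply Lemma \ref{lem.test}, and note that $m\geq n$ and $2+\lambda_1\leq\Delta+1\leq\Delta^2$.
\end{proof}

\begin{remark}
The same test function handles weighted graphs of bounded average degree. If $2\sum_ew_e^2\geq\sigma n$ for a constant $\sigma>2$, then $\bone^TH(yw^2)\bone\leq n-\sigma ny/(1+y)$. So the conclusion of Theorem \ref{th.avg} holds with $\sqrt{\sigma-1}$ in place of $\sqrt{d-1}$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{th.cover}]
All circuits of $G_0$ lie in its $2$-core, so by \eqref{eq.trace} passing to the $2$-core does not change the nonzero eigenvalues of $B(w^2)$. The $2$-core is connected, and since $\rho(G_0)>1$ it is neither empty nor a cycle. Its non-backtracking matrix is therefore irreducible \cite{KS00}, and $\rho(G_0)$ is a simple eigenvalue.

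Hence $\det(I-yB(w^2))<0$ for $y$ slightly larger than $1/\rho(G_0)$. Fix such a $y<1/\theta^2$. By \eqref{eq.ihara}, the matrix $H(yw^2)$ of $G_0$ has a negative eigenvalue. Let $f_0$ be a corresponding unit eigenvector. In a $k$-fold cover, both the number of edges and the value of \eqref{eq.form} at the lift of $f_0$ are multiplied by $k$. Also, $\lambda_1$ is at most the maximum degree of $G_0$. The theorem now follows from Lemma \ref{lem.test}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.er}]
The graph $G(n,d/n)$ converges locally, in probability, to the Galton-Watson tree with Poisson$(d)$ offspring. Let $o$ be the root of this tree. For a function $f$ on the tree, the analog of $f^TH(y)f/n$ is
\[ \mathcal E(f)=\E\left[f_o^2+\frac1{1-y^2}\sum_{v\sim o}\left(y^2f_o^2-yf_of_v\right)\right]. \]
Let $Z_k(v)$ be the number of vertices at distance $k$ from $v$, and let $f_v=\lim_kd^{-k}Z_k(v)$. At the root this is the usual martingale limit. It exists almost surely and in $L^2$, with mean $1$ and second moment $M=d/(d-1)$.

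By size-biasing of the Poisson distribution, the expected sum over $v\sim o$ is $d$ times the expectation of a single term, computed in two independent trees whose roots $o,v$ are joined by an edge. If $U,U'$ are the martingale limits of these two trees, then in the joined tree $f_o=U+U'/d$ and $f_v=U'+U/d$. Therefore
\begin{align*}
(1-y^2)\,\mathcal E(f)&=(1-y^2)M+dy^2\left(M+\frac M{d^2}+\frac2d\right)-dy\left(1+\frac1{d^2}+\frac{2M}d\right)\\
&=(1-dy)\left(M(1-y)-\frac yd\right).
\end{align*}
At $y=1/d$ the second factor equals $1-d^{-2}>0$. So we can fix $y\in(1/d,1/\theta^2)$ with $\mathcal E(f)<0$.

The functions $g_v=\min\{b,d^{-k}Z_k(v)\}$ converge to $f_v$ in $L^2$ as $b,k\rightarrow\infty$, both at the root of the original tree and at the two roots of the joined tree. Fix $b$ and $k$ with $\mathcal E(g)<0$, and define $g$ on $G(n,d/n)$ by the same formula. Then $g^TH(y)g/n$ is the average over vertices $u$ of a quantity that depends only on the ball of radius $k+1$ around $u$ and has absolute value $O(1+\deg u)$. The degrees have bounded second moment, so by local convergence this average tends to $\mathcal E(g)$ in probability. Also $m/n\rightarrow d/2$, and $\lambda_1\rightarrow d$ by \eqref{eq.blm}. Lemma \ref{lem.test}, applied to $g/b$, gives the first statement. The second follows from the first and \eqref{eq.blm}.
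\end{proof}

\section{Proof of Theorem \protect\ref{th.bulk}}

Let $\Delta$ bound the degrees. Suppose that (i) holds, and fix $\epsilon>0$. Since $\lambda_1\leq\Delta$, property (A) of Theorem \ref{th.main} at the threshold $\theta+\epsilon$ fails for all large $m$. So (B) holds for all large $m$. Letting $\epsilon$ tend to zero slowly gives (ii).

Now suppose that (ii) holds, and fix $\theta_1>\theta$. Choose $s,\zeta\in(0,1)$ such that
\[ \theta^2<\frac1s<Q:=\frac{(1+\Delta\zeta)^2}s<\theta_1^2. \]
We use the conductances for the constant function $x=\sqrt s$ and a fixed $\eta\in(0,1/2)$. The constants in $O(\cdot)$ below do not depend on $\eta$ or $m$. Let $Y$ be the set of $\zeta$-two-sided edges.

We first show that $Y$ is small, using the test function $f_u=\gamma(a_u)$. For an edge $\{u,v\}$ write $g=\gamma(a_{uv})$ and $h=\gamma(a_{vu})$. By Claim \ref{claim.cond}, $a_{uv}=g/(1-g)$ and $c_{vu}=sh/(1-sh)$. Hence
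\[ f_u=\frac{g+sh-2sgh}{1-sgh},\qquad\frac{c_{vu}}{1+a_u}=\frac{sh(1-g)}{1-sgh},\qquad\frac{f_v-sf_u}{1-s^2}=\frac h{1-sgh}\left(1-\frac{2sg}{1+s}\right). \]
Since $f_u=\left(\eta D_u+\sum_vc_{vu}\right)/(1+a_u)$, it follows that
\[ (H(s)f)_u=f_u-s\sum_{v\sim u}\frac{f_v-sf_u}{1-s^2}=\frac{\eta D_u}{1+a_u}-\frac{s(1-s)}{1+s}\sum_{v\sim u}\frac{\gamma(a_{uv})\gamma(a_{vu})}{1-s\gamma(a_{uv})\gamma(a_{vu})}. \]
On an edge of $Y$ the numbers $g,h,f_u,f_v$ are all at least $\zeta/2$. Multiplying by $f_u$ and summing over $u$, we get
\[ f^TH(s)f\leq O(\eta m)-\frac{s(1-s)}{1+s}\cdot\frac{\zeta^3}4\,|Y|. \]
By (ii) and Claim \ref{claim.robust}, the left-hand side is at least $-o(m)$. Thus $|Y|=O(\eta m)$ for large $m$.

Next we count walks in $G-Y$. Fix an arc $vv'$ of $G-Y$, and let $c_1\geq c_2\geq\cdots$ be the values $c_{uv}$ of the arcs $uv$ of $G-Y$ with $u\neq v'$, padded with zeros. If $c_2\geq\zeta$, then the edge corresponding to $c_1$ has $a_{uv}\geq c_1\geq\zeta$ and $a_{vu}\geq c_2\geq\zeta$, which is impossible outside $Y$. So $b:=\sum_{i\geq2}c_i\leq\Delta\zeta$, and
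\[ s\sum_u\gamma(a_{uv})=\sum_i\gamma(c_i)\leq\gamma(c_1)+b\leq(1+b)^2\gamma(c_1+b)\leq sQ\,\gamma(a_{vv'}), \]
where the first sum is over the same arcs $uv$.

Let $B'$ be the non-backtracking matrix of $G-Y$, extended by zeros to all arcs of $G$. Since $\eta/2\leq\gamma(a_{uv})\leq1$, iterating the last inequality shows that the entries of $(B')^k$ sum to at most $4mQ^k/\eta$. For fixed $k$, these entries are bounded, and they are $0$ or $1$ outside the $o(m)$ rows that lie near a short cycle. So the squared Frobenius norm of $(B')^k$ is at most $4mQ^k/\eta+o(m)$. Choose $k=O(\log(1/\eta))$ with $(Q/\theta_1^2)^k\leq\eta^2$. Then, for large $m$, only $O(\eta m)$ singular values of $(B')^k$ exceed $\theta_1^k$.

The matrix $B-B'$ has rank at most $4|Y|$, so $B^k-(B')^k$ has rank at most $4k|Y|$. Hence only $O(k\eta m)$ singular values of $B^k$ exceed $\theta_1^k$, and none exceeds $\Delta^k$. Apply Weyl's inequality between products of eigenvalues and products of singular values to $(B/\theta_1)^k$. Taking logarithms and dividing by $k$, we get, for large $m$,
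\[ \sum_{i:\ |\lambda_i|>\theta_1}\log\frac{|\lambda_i|}{\theta_1}\leq O(k\eta m)\log\Delta=O\left(m\eta\log\frac1\eta\right). \]
Since $\eta$ is arbitrary, the left-hand side is $o(m)$. This holds for every $\theta_1>\theta$, which proves (i).

\end{document}
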